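\documentclass[11pt]{amsart}
\usepackage[left=1in, right=1in, top=1.5in, bottom=1.5in]{geometry}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\K}{{\mathcal K}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\dist}{\operatorname{dist}}

\newcounter{main}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}[main]{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Rigidity of power-law unimodal maps with large real exponent}
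\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Given any sufficiently large real number $\ell$, we show that an infinitely renormalizable map of bounded type in the family $f_c(x)=|x|^\ell+c$ is determined by its kneading sequence. We also show that the family is positively transverse at all superattracting and all summable parameters. The lower bound on $\ell$ does not depend on the combinatorics. We extend the Thurston pullback to the plane by inserting a sector of arbitrary angle, and exhibit a norm on vector fields that this operation does not increase.
\end{abstract}
\maketitle

\section{Introduction}
Much of what is known about the dynamics of interval maps has been learned in the complex plane. When $\ell$ is an even integer, the maps $f_c(x)=|x|^\ell+c$ are polynomials, and the Thurston pullback operator does not expand the Teichm\"uller metric. This contraction lies behind the monotonicity of entropy (\cite{MT}, \cite{Tsu}), transversality at summable parameters (\cite{Avi}, \cite{Lev}), and Sullivan's rigidity theorem for infinitely renormalizable maps of bounded type (\cite{Sul}). For any other real $\ell>1$, the map $f_c$ has no holomorphic extension to a neighborhood of its critical point. Experiments show the same behaviour, and proving it is a long-standing problem (see \cite{dMvS}, \cite{LSvS}).

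In this article, we study this problem for large real exponents. Earlier results in this direction tie the exponent to the combinatorics. Levin, Shen and van Strien (\cite{LSvS}) proved positive transversality at a superattracting parameter once $\ell$ exceeds a bound that depends on its kneading sequence. Martens (\cite{Mar}) constructed periodic points of renormalization for every $\ell>1$. Gorbovickis and Yampolsky (\cite{GY}) proved hyperbolicity of renormalization, for a given combinatorial bound, when $\ell$ is close enough to an even integer. A recent preprint of Benedicks and Rodrigues (\cite{BR}) addresses monotonicity of entropy for general exponents through a pullback operator on Teichm\"uller space; we do not use it.

Our starting point is a construction of Mukundan (\cite{Muk}). To pass from degree $d$ to degree $d+1$, one slits the plane along a leg of a spider and glues in a sector that the postcritical orbit never visits. This is an arc blow-up in the sense of \cite{PT}. The combinatorics is unchanged, so the pullback operators of all large degrees act on one space, where they can be compared. In \cite{Muk} this is used to approximate exponential maps by polynomials. We allow the empty sector to have \emph{any} angle, which makes the degree a real parameter. Gluing in such a sector has a cost. We show that when the degree is large, averaging across the sector saves more than the gluing costs.

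\subsection{Results}
The kneading sequence of $f_c$ is the sequence of signs of the derivatives $(f_c^{\circ n})'(c)$, $n\geq1$. We call $c$ \emph{summable} if the orbit of $c$ is bounded, avoids $0$, and satisfies $\sum_k|(f_c^{\circ k})'(c)|^{-1}<\infty$.

\begin{maintheorem}\label{thm:A}
There exists an absolute constant $\ell_0$ such that the following hold for every real $\ell\geq\ell_0$.
\begin{enumerate}
\item If $f_c$ is infinitely renormalizable of bounded type, then no other parameter has the same kneading sequence as $c$.
\item If $0$ has exact period $N$ under $f_c$, or if $c$ is summable and $N=\infty$, then
\[
\sum_{0\leq k<N}\frac{1}{(f_c^{\circ k})'(c)}>0 .
\]
\end{enumerate}
Furthermore, the kneading sequence and the topological entropy of $f_c$ are monotone in $c$.
\end{maintheorem}

In view of \cite{BR}, we claim no priority for the last sentence or for the periodic case of (2). The new statements are (1), the summable case of (2), and the lemmas below. We do not reach the exponents below $\ell_0$ or combinatorics of unbounded type, and we do not prove convergence of renormalization.

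The infinitesimal Thurston pullback by $f_a$ acts on a vector field $v$ on $\R$ by
\[
L_av(x)=\frac{v(f_a(x))-v(a)}{f_a'(x)}\quad(x\neq0),\qquad L_av(0)=0 .
\]
We represent $v$ by a Beltrami coefficient $\mu$ on the upper half-plane $\HH$. In place of $\|\mu\|_\infty$, we use the supremum $\|\mu\|$ of the quadratic means of $\mu$ against slowly varying weights (see Section~\ref{sec:weights}). We call $\mu$ \emph{radial} on a set if it is a real function times $z/\bar z$ there. Let $\Gamma=\{\pi/4<\arg z<3\pi/4\}$. Our first step is the insertion of the sector.

\begin{lemma}\label{lem:insert}
There exists $\ell_0$ such that for all $\ell\geq\ell_0$ and $a\in\R$, there is a real-linear operator $\K_a$ on $\{\mu:\|\mu\|<\infty\}$ with the following properties.
\begin{enumerate}
\item If $\mu$ is bounded and represents $v$, then $\K_a\mu$ is bounded and represents $L_av$.
\item $\K_a\mu$ is radial on $\Gamma$.
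\item $\|\K_a\mu\|\leq\|\mu\|$.
\end{enumerate}
\end{lemma}

In the remaining lemmas, $\ell\geq\ell_0$. Property (2) makes the contraction strict on each fixed functional.

\begin{lemma}\label{lem:strict}
Let $m$ be a finite signed measure on $\R$ with compact support that annihilates affine functions. Let $a\in\R$ and $0<\rho\leq1$. If $\int v\,dm=\rho\int L_av\,dm$ for every $v$ represented by a bounded $\mu$, then $m=0$.
\end{lemma}

Next, we pull back infinitely many times. For $\mu$ on $\HH$, let
\[
e(\mu,R)=\sup_{r\geq R}\;r^{-2}\int_{\HH\cap\{r<|z|<2r\}}|\mu|^2 .
\]
Bounded geometry and chains are defined in Sections~\ref{sec:bounds} and~\ref{sec:pullback}.

\begin{lemma}\label{lem:liouville}
Let $f_c$ have bounded geometry, and let $(g_j)_{j\geq0}$ be a chain over $f_c$ with critical values $a_j$. Suppose that $\mu_j=\K_{a_j}\mu_{j+1}$ and $\|\mu_j\|\leq1$ for all $j$, and that $\sup_je(\mu_j,R)\to0$ as $R\to\infty$. Then $\mu_0=0$.
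\end{lemma}

From this we deduce that the nonlinear pullback operator $\sigma$ of $f_c$ attracts quasisymmetric maps to the identity.

\begin{lemma}\label{lem:converge}
Let $f_c$ have bounded geometry, and let $h$ be a quasisymmetric homeomorphism of $\R$ that equals the identity outside a compact set. Then for every $x\in\R$,
\[
\frac{(\sigma^{\circ k}h)(x)}{(\sigma^{\circ k}h)(c)}\longrightarrow\frac xc\qquad\text{as }k\to\infty .
\]
\end{lemma}

Several ingredients are adapted from the polynomial case. The passage from Lemma~\ref{lem:strict} to transversality is the argument of \cite{Tsu} and \cite{Lev}. Lemma~\ref{lem:converge} is a form of Sullivan's pullback argument (\cite{Sul}). In Lemma~\ref{lem:liouville} we play two incompatible line fields against each other, in the spirit of \cite{McM}.

\subsection{Organization of the paper}
Section~\ref{sec:background} contains background on real bounds and vector fields, and defines the norm. In Section~\ref{sec:insert} we construct $\K_a$ and prove Lemma~\ref{lem:insert}. Lemmas~\ref{lem:strict}, \ref{lem:liouville} and~\ref{lem:converge} are proved in Sections~\ref{sec:strict}, \ref{sec:liouville} and~\ref{sec:converge}. Theorem~\ref{thm:A} is proved in Section~\ref{sec:main}.

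\section{Background}\label{sec:background}
Throughout, $\ell\geq80$ is real. Given $c$, we write $c_n=f_c^{\circ n}(0)$ and let $P$ be the closure of $\{c_n:n\geq0\}$. We write $X\asymp Y$ when $X/Y$ is bounded above and below by positive constants.

\subsection{Main sheets and kneading sequences}
The two sectors $|\arg(\pm z)|<\pi/\ell$ are the \emph{main sheets}. On each of them, $f_a$ extends as the conformal map $(\pm z)^\ell+a$ onto $\C\setminus(-\infty,a]$. Both inverse branches send non-real points to non-real points.

Let $\Theta_n(c)=\sign(c_1\cdots c_n)\in\{-1,0,1\}$, so that $(\Theta_n(c))_{n\geq1}$ is the kneading sequence. We order such sequences lexicographically. Topological entropy is a monotone function of the kneading sequence (\cite{MT}).

\subsection{Real bounds}\label{sec:bounds}
The map $f_c$ is \emph{infinitely renormalizable of bounded type} if it has renormalization periods $q_1<q_2<\cdots$ with $q_{m+1}/q_m$ bounded. In this case $I_m=[-|c_{q_m}|,|c_{q_m}|]$ is a periodic interval of period $q_m$.

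\begin{definition}\label{def:bg}
The map $f_c$ has \emph{bounded geometry} if $c<0$, $P$ is bounded, and there is $\kappa>0$ with the following property. For all $p\in P$ and $\delta\in(0,1]$, there are $n\geq0$, $d>0$ and intervals $p\in T'\subset T$ such that
\begin{enumerate}
\item $f_c^{\circ n}$ maps $T$ diffeomorphically onto $[-(1+\kappa)d,(1+\kappa)d]$, and $T'$ onto $[-d,d]$;
\item $\kappa\delta\leq|T'|\leq\delta$;
\item $|f_c^{\circ n}(p)|=d$ if $p=c$.
\end{enumerate}
\end{definition}

We use Sullivan's real a priori bounds in the following form. Their proofs are real and hold for every exponent $\ell>1$; see \cite{Sul}, \cite[Chapter~VI]{dMvS} and \cite{Mar}.

\begin{theorem}\label{thm:realbounds}
Let $f_c$ be infinitely renormalizable of bounded type.
\begin{enumerate}
\item There is $\tau>0$ such that, for all $m$, the map $f_c^{\circ(q_m-1)}$ sends a neighborhood of $f_c(I_m)$ diffeomorphically onto $(1+\tau)I_m$.
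\item For $p\in P$, let $T_m(p)\ni p$ be the diffeomorphic pullback of $I_m$ along the cycle of $I_m$. Then $|T_m(p)|\to0$ and $|T_{m+1}(p)|\asymp|T_m(p)|$, uniformly in $p$ and $m$.
\item If $f_{c'}$ has the same kneading sequence, then $c_n\mapsto c'_n$ extends to an increasing quasisymmetric homeomorphism of $\R$.
\end{enumerate}
\end{theorem}

Taking $T'=T_m(p)$ for a suitable $m$, we see that such a map has bounded geometry.

\subsection{Vector fields}
We extend each function $\mu$ on $\HH$ to the plane by $\mu(\bar z)=\overline{\mu(z)}$. A bounded $\mu$ \emph{represents} $v:\R\to\R$ if $v=V|\R$ for a continuous $V:\C\to\C$ with
\[
V(\bar z)=\overline{V(z)},\qquad V(z)=O(|z|\log|z|)\text{ at }\infty,\qquad 2\bar\partial V=\mu\ \text{ in distributions}.
\]
Every bounded $\mu$ has such a $V$, unique up to a real affine function. It lies in $W^{1,p}_{\rm loc}$ for all $p<\infty$, and
\[
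|V(w)-V(a)|=O\big(|w-a|(1+|\log|w-a||)\big).
\]
For distinct real $x_1,x_2,x_3$, the Cauchy--Pompeiu formula gives the second divided difference of $v$:
\begin{equation}\label{eq:pompeiu}
v[x_1,x_2,x_3]=-\frac1\pi\Re\int_\HH q\,\mu,\qquad q(z)=\frac1{(z-x_1)(z-x_2)(z-x_3)} .
\end{equation}

\subsection{Tame weights}\label{sec:weights}
A \emph{weight} is a positive integrable function $\omega$ on $\HH$. We regard it as an area density and change coordinates accordingly.

\begin{definition}
A weight $\omega$ is \emph{tame} if $\log(y^2\omega)$ is $8$-Lipschitz for the hyperbolic metric $|dz|/y$, where $y=\Im z$. We set
\[
\|\mu\|^2=\sup\Big\{\int_\HH|\mu|^2\omega\ :\ \omega\text{ tame},\ \int_\HH\omega=1\Big\}.
\]
\end{definition}

Tameness is preserved by isometries of $\HH$, and by sums and integrals of finite total mass. Clearly $\|\mu\|\leq\|\mu\|_\infty$.

On the strip $\{t+is:0<s<\pi L\}$, the hyperbolic density is $1/\varrho_L$, where $\varrho_L(s)=L\sin(s/L)$. A density $\omega$ on this strip is tame if and only if $|\nabla\log(\varrho_L^2\omega)|\leq8/\varrho_L$. Hence
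\begin{equation}\label{eq:strip}
\omega\text{ tame}\implies|\nabla\log\omega|\leq 10/\varrho_L,
\qquad\text{and for }L=1,\quad |\nabla\log\omega|\leq6\implies\omega\text{ tame}.
\end{equation}

\begin{proposition}\label{prop:zygmund}
Let $\mu$ represent $v$, let $x_1<x_2<x_3$, and put $r=(x_3-x_2)/(x_2-x_1)$. Then, for an absolute constant $C$,
\[
\Big|\frac{v(x_3)-v(x_2)}{x_3-x_2}-\frac{v(x_2)-v(x_1)}{x_2-x_1}\Big|\leq C\|\mu\|(1+|\log r|).
\]
\end{proposition}
\begin{proof}
For $q$ as in \eqref{eq:pompeiu}, we have $|\nabla\log(y^2|q|)|\leq5/y$, so $|q|$ is tame. By the Cauchy--Schwarz inequality, $\int|q||\mu|\leq\|\mu\|\int|q|$. Finally, $(x_3-x_1)\int|q|\leq C(1+|\log r|)$.
\end{proof}

In particular, the fields $v$ with $\|\mu\|\leq1$ and $v(0)=v(1)=0$ are equicontinuous on compact sets.

\subsection{The pullback operator}\label{sec:pullback}
Fix $c$. For an increasing homeomorphism $h$ of $\R$, let
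\[
(\sigma h)(x)=\sign(x)\,\big(h(f_c(x))-h(c)\big)^{1/\ell}.
\]
This is an odd increasing homeomorphism with $f_{h(c)}\circ\sigma h=h\circ f_c$, and $\sigma$ fixes the identity. Suppose that a family $h_\lambda$ has velocity $v$, meaning that $\partial_\lambda h_\lambda=v\circ h_\lambda$. Differentiating the last relation shows that $\sigma h_\lambda$ has velocity $L_{h_\lambda(c)}v$.

\begin{definition}
A \emph{chain over $f_c$} is a sequence $(g_j)_{j\geq0}$ of odd, increasing, uniformly quasisymmetric homeomorphisms of $\R$ such that $g_j(1)\asymp1$ and $g_j=\sigma g_{j+1}$. Its \emph{critical values} are $a_j=g_{j+1}(c)$. Thus $f_{a_j}\circ g_j=g_{j+1}\circ f_c$.
\end{definition}

\section{Proof of Lemma~\ref{lem:insert}}\label{sec:insert}
Fix $a\in\R$. In this section, $C$ denotes absolute constants.

We use one coordinate $\zeta=t+is$ in both planes, with $z=e^{\zeta/\ell}$ and $w=a+e^\zeta$. The first quadrant of the $z$-plane is the strip $0<s<\pi\ell/2$, and the upper half of the $w$-plane is the strip $0<s<\pi$. We lay down an even number of copies of the second strip inside the first. The rest of the first strip is the inserted sector.

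\subsection{Construction of $\K_a$}
Let $\|\mu\|<\infty$, and write
\[
\nu(\zeta)=\mu(a+e^\zeta)e^{-2is}=\alpha+i\beta,\qquad
\alpha=\alpha_0(t)+\sum_{n\geq1}\alpha_n(t)\cos ns,\qquad\beta=\sum_{n\geq1}\beta_n(t)\sin ns .
\]
Define the mean square $M$ and the deviation $D\geq0$ by
\[
M(t)=\frac1\pi\int_0^\pi|\nu|^2ds,\qquad
D(t)^2=M-\alpha_0^2=\frac1{2\pi}\int_0^{2\pi}|\nu-\alpha_0|^2ds=\frac12\sum_{n\geq1}(\alpha_n^2+\beta_n^2).
\]
By \eqref{eq:strip}, $e^{-|t-t_0|}$ is tame on $0<s<\pi$. Hence $\int_{t_0}^{t_0+1}M\leq C\|\mu\|^2$ for all $t_0$. Put
\begin{align*}
A_n(t)&=\frac12\int_{-\infty}^te^{-n(t-\tau)}(\alpha_n-\beta_n)\,d\tau-\frac12\int_t^\infty e^{-n(\tau-t)}(\alpha_n+\beta_n)\,d\tau,\\
A^*(t,s)&=\sum_{n\geq1}A_n(t)\cos ns,\qquad E(t,s)=2A^*(t,s)-A^*(t,0)-\int_0^s\beta(t,s')\,ds' .
\end{align*}
Let $\vartheta(u)=(\sum_{n\geq1}e^{-2n|u|})^{1/2}=(e^{2|u|}-1)^{-1/2}$. This kernel is integrable and decays like $e^{-|u|}$. The Cauchy--Schwarz inequality in $n$ gives $\sum|A_n|\leq2\,\vartheta*D$, and so
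\begin{equation}\label{eq:E}
|E(t,s)|\leq C\,(D+\vartheta*D)(t).
\end{equation}

Let $s_2$ be the largest multiple of $2\pi$ not exceeding $\pi\ell/4$, and let $s_1=s_2-2\pi$. Note that $s_1\geq\pi\ell/5$. Let $\chi(s)$ equal $1$ for $s\leq s_1$, equal $0$ for $s\geq s_2$, and be affine in between. For $0<s<\pi\ell/2$, define
\begin{equation}\label{eq:K}
\tilde\nu=\alpha_0+\chi(\nu-\alpha_0)+i\chi'E,\qquad (\K_a\mu)(z)=\tilde\nu(\zeta)\,z/\bar z .
\end{equation}
Extend to $\HH$ by $(\K_a\mu)(-\bar z)=\overline{(\K_a\mu)(z)}$.

For $s\geq s_2$, the function $\tilde\nu=\alpha_0$ is real. This proves property (2). On the main sheets we have $\chi=1$, and there
\begin{equation}\label{eq:main}
\K_a\mu=(\mu\circ f_a)\,\overline{f_a'}/f_a' .
\end{equation}

\subsection{Boundary values}
\begin{proposition}\label{prop:boundary}
If $\mu$ is bounded and represents $v$, then $\K_a\mu$ is bounded and represents $L_av$.
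\end{proposition}
\begin{proof}
Boundedness follows from \eqref{eq:E}. Let $V$ be the extension of $v$, and set
\[
U(\zeta)=e^{-\zeta}\big(V(a+e^\zeta)-V(a)\big)=A+iB .
\]
Then $U=O(1+|t|)$. The functions $A$ and $B$ are $2\pi$-periodic in $s$, with $A$ even and $B$ odd. The equation $2\bar\partial U=\nu$ reads
\[
A_t-B_s=\alpha,\qquad A_s+B_t=\beta .
\]
The mean $A_0(t)$ of $A$ satisfies $A_0'=\alpha_0$. If $\hat A_n,\hat B_n$ are the cosine and sine coefficients of $A,B$, then
\[
(\hat A_n\pm\hat B_n)'\mp n(\hat A_n\pm\hat B_n)=\alpha_n\pm\beta_n .
\]
Each of these equations has only one solution of at most linear growth. It follows that $\hat A_n=A_n$, that is, $A-A_0=A^*$.

Let $W(t,s)=\int_0^sB(t,s')\,ds'$. This function vanishes for $s\in2\pi\mathbb Z$. Since $B_t=\beta-A_s$, we have $A^*-W_t=E$. Define
\[
\tilde U=\tilde A+i\tilde B,\qquad \tilde A=A_0+\chi A^*,\qquad\tilde B=\chi B-\chi'W .
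\]
The jumps of $\chi'$ occur where $W=0$, so $\tilde U$ is continuous and locally Sobolev. It equals $U$ for $s\leq s_1$, and it is real for $s\geq s_2$. Away from $s_1$ and $s_2$,
\[
\tilde A_t-\tilde B_s=\alpha_0+\chi(\alpha-\alpha_0),\qquad \tilde A_s+\tilde B_t=\chi\beta+\chi'E .
\]
Thus $2\bar\partial\tilde U=\tilde\nu$.

Put $\tilde V(z)=z\tilde U(\zeta)/\ell$ on the first quadrant. This field is tangent to both axes, so it extends continuously to $\C$ by reflection. It is $O(|z|\log|z|)$ at infinity and satisfies $2\bar\partial\tilde V=\K_a\mu$. For $x>0$,
\[
\tilde V(x)=\frac x\ell\cdot\frac{v(f_a(x))-v(a)}{x^\ell}=L_av(x),
\]
and both sides are odd in $x$.
\end{proof}

\subsection{Transporting weights}\label{sec:transport}
Let $\omega$ be a tame weight in the $z$-plane. Since $|\K_a\mu|$ is invariant under $z\mapsto-\bar z$, we add to $\omega$ its reflection and restrict to the first quadrant. This keeps the mass and the integral of $|\K_a\mu|^2$. We write the result as a density $\omega(t,s)$ on $0<s<\pi\ell/2$. It satisfies the tameness condition with $L=\ell$. Let
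\[
\Omega(t)=\int_0^{\pi\ell/2}(1-\chi(s))\,\omega(t,s)\,ds .
\]
For $s\geq s_1$ we have $\varrho_\ell(s)\geq\ell/2$, so $|\nabla\log\omega|\leq20/\ell$ there. Therefore
\begin{equation}\label{eq:Omega}
|(\log\Omega)'|\leq20/\ell,\qquad \omega(t,s)\leq C\,\Omega(t)/\ell\quad\text{for }s_1\leq s\leq\pi\ell/2 .
\end{equation}

Given a $1$-Lipschitz function $b:\R\to[0,\frac12]$, define a weight on $0<s<\pi$, that is, on the upper half of the $w$-plane, by
\begin{equation}\label{eq:transport}
\omega^b(t,s)=\sum_{\substack{0<s'<s_2\\ s'\equiv\pm s\ (\mathrm{mod}\ 2\pi)}}\chi(s')\,\omega(t,s')\;+\;\frac{1-b(t)}\pi\,\Omega(t).
\end{equation}

\begin{proposition}\label{prop:tame}
For $\ell$ large, $\omega^b$ is tame, and its mass is $\int\omega-\int b\,\Omega\,dt$.
\end{proposition}
\begin{proof}
The formula for the mass is immediate. We first show that each term with $s'<s_1$ is tame. Such a term is the restriction of $\omega$ to a strip $m\pi<s'<(m+1)\pi$, up to translation and reflection. Put $s=s'-m\pi$ and $r=\sin s/\varrho_\ell(s')$. Writing $\omega\sin^2s=r^2\varrho_\ell^2\omega$, we find
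\[
\sin s\,\big|\nabla\log(\omega\sin^2s)\big|\leq8r+2\,|\cos s-r\cos(s'/\ell)| .
\]
We need the right side to be at most $8$.

If $m\geq1$, then $\varrho_\ell(s')\geq2s'/\pi\geq2$. So $r\leq\frac12$, and the right side is at most $7$.

If $m=0$, then $s'=s$ and $\varrho_\ell(s)\geq\varrho_2(s)$, so $r\leq\cos(s/2)$. Hence $1-\cos s\leq4(1-\cos(s/2))\leq4(1-r)$. Also
\[
-(1-\cos s)\leq\cos s-r\cos(s/\ell)\leq1-r,
\]
where the upper bound uses $\cos s\leq\cos(s/\ell)$. So the right side is at most $8r+8(1-r)=8$.

Now let $Y$ be the sum of the two terms with $s_1<s'<s_2$ and the last term of \eqref{eq:transport}. Then $Y\geq\Omega/2\pi$, and \eqref{eq:Omega} gives $|\nabla Y|\leq(1+C/\ell)\Omega/\pi$. For large $\ell$ we get $|\nabla\log Y|\leq6$, so $Y$ is tame by \eqref{eq:strip}.
\end{proof}

\subsection{The energy estimate}
\begin{proposition}\label{prop:energy}
There exists $\ell_0$ such that for $\ell\geq\ell_0$, and all $\mu$, $\omega$ and $b$ as above,
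\[
\int_\HH|\K_a\mu|^2\omega\;\leq\;\int_\HH|\mu|^2\omega^b+\int_\R\Big(bM-\frac12D^2\Big)\Omega\,dt .
\]
\end{proposition}
\begin{proof}
The real part of $\tilde\nu$ is the convex combination $\chi\alpha+(1-\chi)\alpha_0$, and its imaginary part is $\chi\beta+\chi'E$. Hence
\[
|\tilde\nu|^2\leq\chi|\nu|^2+(1-\chi)\alpha_0^2+\big(2|\chi'||\beta||E|+\chi'^2E^2\big).
\]
The bracket vanishes outside $s_1<s<s_2$. By \eqref{eq:E}, its integral over this period is at most $C(D+\vartheta*D)^2$. By \eqref{eq:Omega}, its integral against $\omega$ is therefore at most
\[
\frac C\ell\int(D+\vartheta*D)^2\,\Omega\,dt\leq\frac{C'}\ell\int D^2\,\Omega\,dt .
\]
The last step is Young's inequality. It applies because $\Omega(t)^{1/2}\leq e^{|t-\tau|/2}\Omega(\tau)^{1/2}$ and $\int\vartheta(u)e^{|u|/2}du<\infty$. The integrals are finite, since $D^2\leq M$ and $\Omega$ is tame on $0<s<\pi$.

Choose $\ell_0\geq2C'$, large enough for Proposition~\ref{prop:tame}. As $\alpha_0^2=M-D^2$, we obtain
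\[
\iint|\tilde\nu|^2\omega\leq\iint\chi|\nu|^2\omega+\int\Big(M-\frac12D^2\Big)\Omega\,dt .
\]
On the other hand, $|\nu|$ is even and $2\pi$-periodic in $s$, so
\[
\int_\HH|\mu|^2\omega^b=\iint\chi|\nu|^2\omega+\int(1-b)M\,\Omega\,dt .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:insert}]
Property (1) is Proposition~\ref{prop:boundary}, and (2) was noted after \eqref{eq:K}. For (3), take $b=0$ in Propositions~\ref{prop:tame} and~\ref{prop:energy}. This gives $\int|\K_a\mu|^2\omega\leq\|\mu\|^2\int\omega$ for every tame $\omega$.
\end{proof}

From now on, $\ell\geq\ell_0$ is fixed, and constants may depend on it.

\section{Proof of Lemma~\ref{lem:strict}}\label{sec:strict}
Suppose that $m\neq0$. Its Cauchy transform $q(z)=\int(z-x)^{-1}dm(x)$ is then not identically zero on $\HH$. Choose distinct real points $p_1,p_2$ outside the support of $m$. Since $m$ annihilates affine functions,
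\[
q=\int q_x\,dm(x),\qquad q_x(z)=\frac{(x-p_1)(x-p_2)}{(z-x)(z-p_1)(z-p_2)} .
\]
In particular, $q=O(|z|^{-3})$ at infinity, and $|q|$ is bounded by the tame weight $\int|q_x|\,d|m|(x)$. By \eqref{eq:pompeiu}, if $\mu$ represents $v$, then
\[
\int v\,dm=-\frac1\pi\Lambda(\mu),\qquad\text{where }\Lambda(\mu)=\Re\int_\HH q\,\mu .
\]
So the number $S=\sup\{\Lambda(\mu):\mu\text{ bounded},\ \|\mu\|\leq1\}$ is finite and positive.

The function $z^2q$ is not constant, since it is nonzero and tends to $0$ at infinity. So it is not real on all of $\Gamma$. Hence there is a real function $\varphi$ supported in $\Gamma$, with $|\varphi|\leq1$, such that $\psi=i\varphi\,z/\bar z$ satisfies $\Lambda(\psi)>0$.

Let $\mu$ be bounded, with $\|\mu\|\leq1$ and $\Lambda(\mu)>0$. By the hypothesis and Lemma~\ref{lem:insert}(1), $\Lambda(\K_a\mu)=\Lambda(\mu)/\rho\geq\Lambda(\mu)$. Since $\K_a\mu$ is radial on $\Gamma$, for every $\epsilon>0$ we have
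\[
|\K_a\mu+\epsilon\psi|^2=|\K_a\mu|^2+\epsilon^2|\psi|^2 .
\]
Thus $\|\K_a\mu+\epsilon\psi\|\leq\sqrt{1+\epsilon^2}$, and so $\Lambda(\mu)+\epsilon\Lambda(\psi)\leq S\sqrt{1+\epsilon^2}$. Taking the supremum over $\mu$ gives
\[
S+\epsilon\Lambda(\psi)\leq S\sqrt{1+\epsilon^2},
\]
which fails for small $\epsilon$. \qed

\section{Proof of Lemma~\ref{lem:liouville}}\label{sec:liouville}
Let $P_j=g_j(P)$. Note that the $a_j$ are bounded, that $a_j\in P_{j+1}$, and that $f_{a_j}(P_j)\subset P_{j+1}$. Constants in this section may depend on $f_c$ and the chain, but not on $j$.

We will transport a weight forward by \eqref{eq:transport}. The term $D^2$ in Proposition~\ref{prop:energy} lets us discard part of the mass at each passage through the inserted sector. We then show that all the mass is eventually discarded.

\subsection{Univalent branches}
\begin{proposition}\label{prop:branch}
There is $\kappa_1>0$ with the following property. For all $j\geq0$, $p\in P_j$ and $\delta\in(0,1]$, there are $n\geq0$, $d>0$ and a univalent map $G:\D\to\C$, real on $(-1,1)$, such that
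\begin{enumerate}
\item $F=f_{a_{j+n-1}}\circ\cdots\circ f_{a_j}$ is defined on $G(\D)$ through main sheets, and $F(G(u))=du$;
\item $\kappa_1\delta\leq|G'(0)|\leq\delta/\kappa_1$;
\item $p=G(u_p)$ with $|u_p|\leq1-\kappa_1$, and $|u_p|\geq\kappa_1$ if $p=g_j(c)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Definition~\ref{def:bg} at $g_j^{-1}(p)$, at a scale chosen so that $|g_j(T')|\asymp\delta$. This is possible by uniform quasisymmetry. Since $F\circ g_j=g_{j+n}\circ f_c^{\circ n}$ and $g_{j+n}$ is odd, $F$ maps $g_j(T)$ diffeomorphically onto an interval $[-d,d]$. It maps $g_j(T')$ onto $[-d',d']$, where $d'/d$ is bounded away from $0$ and $1$.

The inverse branches on the main sheets preserve non-real points. So the inverse of $F$ extends univalently from $(-d,d)$ to the disk of radius $d$. Rescale this extension to obtain $G$. Then (1) and (3) are clear, and (2) follows from the Koebe distortion theorem.
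\end{proof}

\subsection{Deviation from the radial direction}
Let $\nu$, $\alpha_0$, $M$ and $D$ be the functions of Section~\ref{sec:insert} for $\mu=\mu_{j+1}$ and $a=a_j$.

\begin{proposition}\label{prop:deviation}
There is $\eta\in(0,1)$, independent of $j$, such that every interval of length $1/\eta$ in $(-\infty,0]$ contains an interval of length $\eta$ on which $D^2\geq\eta M$ almost everywhere.
\end{proposition}
\begin{proof}
Given $\delta\in(0,1]$, apply Proposition~\ref{prop:branch} at time $j+1$ with $p=a$. By the Koebe theorem, $|G(0)-a|\asymp|G'(0)|\asymp\delta$.

The coefficient $\mu_{j+1+n}$ is radial on $\Gamma$. By \eqref{eq:main}, for $u\in\D\cap\Gamma$, the value of $\nu$ at $\zeta=\log(G(u)-a)$ is therefore a real multiple of $X/\bar X$, where
\[
X=\frac{u\,G'(u)}{G(u)-a}=\frac{G'(0)}{G(0)-a}\,u\,(1+O(|u|)).
\]
The factor $G'(0)/(G(0)-a)$ is real, and the error term is uniform.

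Fix a small $r_0>0$, and let $u$ range over a much smaller fixed disk centered at $r_0e^{i\pi/3}$. Then $X/\bar X$ is close to $e^{2\pi i/3}$. So $\nu$ lies on a line making an angle of at least $\pi/4$ with $\R$, which gives $|\nu-\alpha_0|^2\geq\alpha_0^2/2$.

By the Koebe theorem, the corresponding set of $\zeta$ contains a square of definite size, located at $t=\log\delta+O(1)$. For almost every $t$ in the projection of this square, $D^2$ is at least a definite multiple of $\alpha_0^2$. Since $M=\alpha_0^2+D^2$ and $\delta$ was arbitrary, the statement follows.
\end{proof}

\subsection{Orbits in the main sheets}
The \emph{angle} of a non-real point $z$ is the number $\theta(z)\in(0,\pi/2]$ with $\sin\theta(z)=|\Im z|/|z|$.

\begin{proposition}\label{prop:noorbit}
There is no sequence $(z_j)_{j\geq j_0}$ of non-real points in the main sheets with $z_{j+1}=f_{a_j}(z_j)$ and $\theta(z_j)\to0$.
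\end{proposition}
\begin{proof}
Suppose there is such a sequence. If it is unbounded, then $|z_j|\to\infty$. In that case $\theta(z_{j+1})>\theta(z_j)$ for all large $j$, which is impossible. So the sequence is bounded. Let $y_j=|\Im z_j|$ and $\delta_j=\dist(z_j,P_j)$.

We first show that $y_j/\delta_j$ does not tend to $0$. Suppose it does. Then for large $j$, the point $\Re z_j$ lies in a component $J_j$ of $\R\setminus P_j$. For an open interval $J$, write $\C_J=(\C\setminus\R)\cup J$. The hyperbolic distance $\xi_j>0$ from $z_j$ to $J_j$ in $\C_{J_j}$ tends to $0$.

As $\theta(z_j)$ is small, we have $\Re z_{j+1}>a_j$, and so $J_{j+1}\subset(a_j,\infty)$. The inverse branch taking $z_{j+1}$ to $z_j$ maps $J_{j+1}$ onto an interval $J'$ disjoint from $P_j$, and maps $\C_{J_{j+1}}$ into $\C_{J'}$. By the Schwarz lemma, $z_j$ is within distance $\xi_{j+1}$ of $J'$ in $\C_{J'}$. This distance is small, so $\Re z_j\in J'$ and $J'\subset J_j$. Hence $\xi_j\leq\xi_{j+1}$ for all large $j$, which contradicts $\xi_j\to0$.

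So there is $\epsilon>0$ with $y_j\geq\epsilon\delta_j$ for infinitely many $j$. Along these $j$ we have $\delta_j\to0$, because $y_j\to0$. Let $p\in P_j$ be a point nearest to $z_j$. Apply Proposition~\ref{prop:branch} with $\delta=C\delta_j$, where $C$ is a large constant. By the Koebe theorem, $z_j=G(u)$ for some $u$ with $|u|\leq1-\kappa_1/2$, and $|\Im u|\asymp y_j/\delta_j\geq\epsilon$. Then $z_{j+n}=du$ has angle bounded below independently of $j$. This contradicts $\theta(z_j)\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:liouville}]
Fix $\epsilon>0$ and a tame weight $\omega_0$ of mass $1$. For each $j$, we choose a function $b_j$ as follows.

Divide $(-\infty,0]$ into consecutive intervals of length $1/\eta$. In each of them, choose an interval $I$ as in Proposition~\ref{prop:deviation}, and let $b_j(t)=\dist(t,\R\setminus I)$ on $I$. Since $b_j\leq\eta/2$, we have $b_jM\leq D^2/2$ on $I$.

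Next, fix a large number $t_\epsilon>0$. Let $b_j$ increase affinely from $0$ to $\eta/2$ on $[t_\epsilon,t_\epsilon+1]$, and equal $\eta/2$ after that. Let $b_j=0$ elsewhere. By the hypothesis on $e(\mu_j,R)$, the integral of $M$ over unit intervals beyond $t_\epsilon$ tends to $0$ as $t_\epsilon\to\infty$, uniformly in $j$. Since $\Omega$ varies slowly by \eqref{eq:Omega}, we can choose $t_\epsilon$ so that
\[
\int_{t_\epsilon}^\infty b_jM\,\Omega\,dt\leq\epsilon\int b_j\,\Omega\,dt
\]
for all $j$ and all tame weights.

Define $\omega_{j+1}=(\omega_j)^{b_j}$, using the critical value $a_j$. Let $\Omega_j$ be the function associated with $\omega_j$, and let $m_j$ be the mass of $\omega_j$. Then $m_j-m_{j+1}=\int b_j\Omega_j\,dt$, and Proposition~\ref{prop:energy} gives
\[
\int|\mu_j|^2\omega_j\leq\int|\mu_{j+1}|^2\omega_{j+1}+\epsilon\,(m_j-m_{j+1}).
\]
Summing over $j$ and using $\|\mu_j\|\leq1$, we obtain
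\begin{equation}\label{eq:survive}
\int|\mu_0|^2\omega_0\leq\epsilon+\lim_{j\to\infty}m_j .
\end{equation}

We claim that the limit is $0$. Every interval of length $t_\epsilon+3/\eta+2$ carries a definite amount of $\int b_j\,dt$. By \eqref{eq:Omega}, it follows that $\int\Omega_j\,dt\leq C_\epsilon(m_j-m_{j+1})$. Hence $\sum_j\int\Omega_j\,dt<\infty$. By \eqref{eq:strip} and \eqref{eq:Omega}, for each $\theta_0>0$, the $\omega_j$-mass of $\{\theta(z)\geq\theta_0\}$ is at most $C_{\theta_0}\int\Omega_j\,dt$. These masses are therefore summable in $j$.

Formula \eqref{eq:transport} describes a Markov process with killing. A point is first reflected into the first quadrant, where it has coordinates $(t,s)$. With probability $\chi(s)$, it moves to the point $(t,\pm s\bmod2\pi)$ of the strip $0<s<\pi$. With probability $(1-\chi(s))(1-b_j(t))$, it moves to a uniformly distributed point of $\{t\}\times(0,\pi)$. Otherwise it is killed. If the initial law is $\omega_0$, then the law at time $j$ is $\omega_j$, and $\lim m_j$ is the probability of never being killed.

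By the Borel--Cantelli lemma, almost every surviving trajectory has angle tending to $0$. Such a trajectory eventually stays in the main sheets, where it moves by $f_{a_j}$ up to complex conjugation. Proposition~\ref{prop:noorbit} says that there is no such trajectory. This proves the claim.

Since $\epsilon$ was arbitrary, \eqref{eq:survive} gives $\mu_0=0$.
\end{proof}

\section{Proof of Lemma~\ref{lem:converge}}\label{sec:converge}
We need two further properties of $\K_a$.

\begin{proposition}\label{prop:extra}
Let $a$ range over a bounded set, and let $\|\mu\|\leq1$.
\begin{enumerate}
\item The map $(a,\mu)\mapsto\K_a\mu$ is sequentially continuous for weak convergence in $L^2_{\rm loc}(\HH)$.
\item There are constants $C$ and $R_0$ such that $e(\K_a\mu,R)\leq C\,e(\mu,R^2)+C/R$ for all $R\geq R_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $a$ converges and $\mu$ converges weakly, then the functions $\nu$ converge weakly in $L^2(e^{-|t|/2}dt\,ds)$ on $0<s<\pi$, since they are bounded in this space. By \eqref{eq:E}, the map $\nu\mapsto\tilde\nu$ is real-linear and bounded from this space to $L^2_{\rm loc}$. This proves (1).

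For (2), note that $\int|\tilde\nu|^2ds\leq C(M+(\vartheta*D)^2)$, and that $|z|\geq R$ corresponds to $t\geq\ell\log R$. The integral of $M$ over a unit interval beyond $\log(4R^2)$ is at most $C\,e(\mu,R^2)$. Over any other unit interval it is at most $C$. The latter intervals contribute $O(R^{2-\ell})$ to $\vartheta*D$, by the decay of $\vartheta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:converge}]
Extend $h$ to a quasiconformal map $H$ of $\C$ that commutes with conjugation and equals the identity outside a disk. For $\lambda\in[0,1]$, let $H_\lambda(z)=z+O(1/z)$ be the quasiconformal map whose Beltrami coefficient is $\lambda$ times that of $H$. Put $h_\lambda=H_\lambda|\R$, so that $h_0$ is the identity and $h_1=h$. By \cite{AB}, $h_\lambda(x)$ is smooth in $\lambda$. The velocity of $h_\lambda$ is represented by a coefficient $\mu^0_\lambda$ that is bounded, and supported in a fixed disk, uniformly in $\lambda$.

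Let $h^k_\lambda=\sigma^{\circ k}h_\lambda$. By Section~\ref{sec:pullback} and Lemma~\ref{lem:insert}, its velocity $v^k_\lambda$ is represented by $\mu^k_\lambda$, where
\[
\mu^{k+1}_\lambda=\K_{h^k_\lambda(c)}\,\mu^k_\lambda,\qquad\|\mu^k_\lambda\|\leq C .
\]
We record three bounds, each uniform in $k\geq1$ and $\lambda$.

First, the $h^k_\lambda$ are uniformly quasisymmetric. Indeed, let $r(\lambda)$ be the ratio of the lengths of the images of two adjacent intervals of equal length. Then $r(0)=1$, and Proposition~\ref{prop:zygmund} gives $|(\log r)'|\leq C(1+|\log r|)$. So $\log r$ is bounded, by Gronwall's inequality.

Second, $h^k_\lambda(1)\asymp1$. Let $x_*$ be the positive fixed point of $f_c$. Since $P$ is bounded, $|c|\leq x_*$. Put $y_k=h^k_\lambda(x_*)$. As $h^k_\lambda$ is odd, $y_{k+1}^\ell=y_k+h^k_\lambda(|c|)$ lies in $[y_k,2y_k]$. Hence $y_k\asymp1$, and the claim follows by quasisymmetry. In particular, the critical values $h^k_\lambda(c)$ are bounded.

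Third, $e(\mu^0_\lambda,R)=0$ for large $R$. Iterating Proposition~\ref{prop:extra}(2) gives
\[
e(\mu^k_\lambda,R)\leq\sum_{i\geq0}C^{i+1}R^{-2^i},
\]
which tends to $0$ as $R\to\infty$.

Now fix $x$, and suppose that the conclusion of the lemma fails. The ratio $h^k_\lambda(x)/h^k_\lambda(c)$ equals $x/c$ at $\lambda=0$. So there are $k_i\to\infty$ and $\lambda_i\in[0,1]$ for which its $\lambda$-derivative is bounded away from $0$. Pass to a subsequence such that, for every $j\geq0$,
\[
h^{k_i-j}_{\lambda_i}\to g_j\ \text{ locally uniformly},\qquad\mu^{k_i-j}_{\lambda_i}\to\mu_j\ \text{ weakly in }L^2_{\rm loc}(\HH).
\]
Then $(g_j)$ is a chain over $f_c$. By Proposition~\ref{prop:extra}(1), $\mu_j=\K_{a_j}\mu_{j+1}$. The bounds on $\|\cdot\|$ and $e(\cdot,R)$ pass to weak limits. Lemma~\ref{lem:liouville}, applied to a constant multiple of $(\mu_j)$, gives $\mu_0=0$.

For $q$ as in \eqref{eq:pompeiu}, the coefficients $\mu^{k_i}_{\lambda_i}$ are bounded in $L^2(|q|)$, so they tend weakly to $0$ in that space. Hence every second divided difference of $v_i=v^{k_i}_{\lambda_i}$ tends to $0$. We have $v_i(0)=0$. By equicontinuity, $v_i(y)-v_i(1)y\to0$ locally uniformly in $y$. The derivative of the ratio is
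\[
\frac{v_i(X_i)\,Y_i-X_i\,v_i(Y_i)}{Y_i^2},\qquad X_i=h^{k_i}_{\lambda_i}(x),\quad Y_i=h^{k_i}_{\lambda_i}(c).
\]
This expression does not change when a linear function is subtracted from $v_i$. Since $X_i$ is bounded and $|Y_i|\asymp1$, it tends to $0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:main}
\begin{proposition}\label{prop:rigid}
Suppose that $f_c$ has bounded geometry, and that $c_n\mapsto c'_n$ $(n\geq0)$ extends to an increasing quasisymmetric homeomorphism $h$ of $\R$. Then $c'=c$.
\end{proposition}
\begin{proof}
We may assume that $h$ is the identity outside a compact set. For all $n\geq0$,
\[
(\sigma h)(c_n)=\sign(c_n)\,(c'_{n+1}-c')^{1/\ell}=c'_n .
\]
By induction, the same holds for every $\sigma^{\circ k}h$. Lemma~\ref{lem:converge} with $x=c_2$ gives $c'_2/c'=c_2/c$. As $c$ and $c'$ are negative, this says that $1-|c'|^{\ell-1}=1-|c|^{\ell-1}$.
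\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Part (1) follows from Theorem~\ref{thm:realbounds} and Proposition~\ref{prop:rigid}.

For (2), let $0\leq\rho\leq1$, and put
\[
m_\rho=\sum_{0\leq k<N}\frac{\rho^k}{(f_c^{\circ k})'(c)}\,\delta_{c_{k+1}},\qquad\Delta(\rho)=\int dm_\rho .
\]
The measure $m_\rho$ is finite and has compact support. The only preimage of $c$ is $0$, so $m_\rho$ has an atom of mass $1$ at $c$. Shifting the index, and using $L_cv(0)=0$ when $N<\infty$, we get
\[
\rho\int L_cv\,dm_\rho=\int v\,dm_\rho-\Delta(\rho)\,v(c).
\]
Suppose that $\Delta(\rho)=0$ for some $\rho\in(0,1]$. Then $m_\rho$ annihilates constants. For $v(x)=x$ we have $L_cv=v/\ell$, so the identity shows that $m_\rho$ annihilates $x$ as well. By Lemma~\ref{lem:strict}, $m_\rho=0$, which is false. Since $\Delta$ is continuous and $\Delta(0)=1$, we conclude that $\Delta(1)>0$.

For the last statement, we show by induction on $n$ that $(\Theta_1,\dots,\Theta_n)$ is non-decreasing in $c$. This is clear for $n=1$. Assume it for $n-1$, and let $J$ be a level set of $(\Theta_1,\dots,\Theta_{n-1})$; it is an interval or a point. If $\Theta_{n-1}=0$ on $J$, then $\Theta_n=0$ there. Otherwise $c_n$ is a smooth function of $c$ on $J$, with
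\[
\frac{dc_n}{dc}=(f_c^{\circ(n-1)})'(c)\sum_{0\leq k<n}\frac1{(f_c^{\circ k})'(c)} .
\]
At a zero of $c_n$ in $J$, the point $0$ has exact period $n$. By (2), the function $\Theta_{n-1}c_n$ has positive derivative at each of its zeros. So its sign $\Theta_n$ is non-decreasing on $J$. Monotonicity of entropy follows.
\end{proof}

\begin{example}
Let $q_m=2^m$. For every real $\ell\geq\ell_0$, exactly one map $|x|^\ell+c$ has the Feigenbaum kneading sequence. Existence is classical (\cite{MT}, \cite{dMvS}), and uniqueness is Theorem~\ref{thm:A}(1). The same holds for every bounded sequence of renormalization types, with the same $\ell_0$.
\end{example}

\begin{example}
Let $c=-2^{1/(\ell-1)}$. Then $c$ maps to the fixed point $-c$, and $(f_c^{\circ k})'(c)=-(2\ell)^k$ for $k\geq1$. So $c$ is summable, and the sum in Theorem~\ref{thm:A}(2) equals $(2\ell-2)/(2\ell-1)$.
\end{example}

\end{document}
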